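\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator*{\Exp}{\mathbf{E}}
\DeclareMathOperator*{\Prob}{\mathbf{P}}
\DeclareMathOperator{\disc}{disc}
\newcommand{\ma}{\text{\it MA}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\zoo}{\{0,1\}}
\newcommand{\zoon}{\{0,1\}^n}
\newcommand{\moo}{\{-1,+1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{restate}[1]{\begin{trivlist}\item[\hskip\labelsep
{\bf Theorem~\ref{#1}} (Restated).]\it}{\end{trivlist}}
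\numberwithin{equation}{section}

\newcommand{\mainthm}{For all $n,k\geq2$ there is a function $F:(\zoon)^k\to\moo$ with
\[ N(-F)=O(\log n)\qquad\text{and}\qquad \ma(F)=\Omega(n), \]
where the implied constants are absolute. In particular,
$\coNP_k^{cc}\nsubseteq\MA_k^{cc}$ for every $k=k(n)\geq2$.}

\newcommand{\explicitthm}{Let $n,k\geq2$ and $m=n/2^k$.
\begin{itemize}
\item[\rm(i)] For every constant $\delta>0$, there is an explicit
$F:(\zoon)^k\to\moo$ with $N(-F)=O(\log n)$ and
\[ N(F)=\Omega(m),\qquad R(F)=\Omega(m^{1-\delta}),\qquad
\ma(F)=\Omega(m^{(1-\delta)/2}). \]
\item[\rm(ii)] There is an explicit $F:(\zoon)^k\to\moo$ with
$N(-F)\leq\log^{O(1)}n$ and
\[ N(F)=\Omega(m),\qquad R(F)=\Omega(m),\qquad \ma(F)=\Omega(\sqrt m). \]
\end{itemize}
In particular, an explicit function witnesses
$\coNP_k^{cc}\nsubseteq\MA_k^{cc}$ whenever $k\leq\log n-\omega(\log\log n)$.}

\begin{document}
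\sloppy

\title{An Optimal Separation of $\coNP$ and $\MA$ in Multiparty Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every number of players $k\geq2$, we show that some number-on-forehead
problem $F:(\zoon)^k\to\moo$ has co-nondeterministic complexity $O(\log n)$ and
Merlin-Arthur complexity $\Omega(n)$. Both bounds are optimal. Earlier
separations required $k<\log n$ and gave lower bounds of at most $\sqrt n$.
This proof is nonconstructive. We also give an explicit function with
co-nondeterministic complexity $\log^{O(1)}n$, Merlin-Arthur complexity
$\Omega(\sqrt{n/2^k})$, and randomized and nondeterministic complexity
$\Omega(n/2^k)$, matching the best lower bounds known for any explicit function.
It is built from a DNF formula of polylogarithmic width and linear approximate
degree.
\end{abstract}

\section{Introduction}

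In the number-on-forehead model~\cite{CFL83}, $k$ players evaluate a function
$F:(\zoon)^k\to\moo$ at a point $(x_1,\dots,x_k)$. Player~$i$ knows every
argument other than $x_i$, and the players are charged for the bits they
broadcast. Because their views overlap so heavily, lower bounds are scarce. None
is known for an explicit function with $k\geq\log n$ players, and in that range
most relations among the basic modes of communication have been unknown even
nonconstructively.

\subsection{Previous Work and Our Results}

Write $R(F)$, $N(F)$, $N(-F)$, and $\ma(F)$ for the randomized,
nondeterministic, co-nondeterministic, and Merlin-Arthur complexity of $F$. The
problems for which these quantities are polylogarithmic in $n$ form the classes
$\BPP_k^{cc}$, $\NP_k^{cc}$, $\coNP_k^{cc}$, and $\MA_k^{cc}$. The last class
contains the first two.

Building on the separation of $\NP_k^{cc}$ from $\BPP_k^{cc}$ by David, Pitassi,
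and Viola~\cite{DPV09}, Gavinsky and Sherstov~\cite{GS10} gave an explicit $F$
with $N(-F)=O(\log n)$ and $\ma(F)=n^{\Omega(1)}$ for $k\leq(1-\epsilon)\log n$.
Sherstov later obtained the lower bound $\Omega(\sqrt n/2^kk)^{1/2}$ for set
disjointness~\cite{She14}. The strongest separation to date is also due to
Sherstov~\cite{She22}: for every constant $\delta>0$, there is an explicit $F$
with $N(-F)=O(\log n)$ and
\begin{equation}\label{eq:previous}
N(F),\,R(F)\geq\Omega\left(\frac n{4^kk^2}\right)^{1-\delta},\qquad
\ma(F)\geq\Omega\left(\frac n{4^kk^2}\right)^{(1-\delta)/2}.
\end{equation}
These bounds are nontrivial for $k<\frac12\log n$. For more than $\log n$
players, Beame, David, Pitassi, and Woelfel~\cite{BDPW10} proved
$\NP_k^{cc}\ne\coNP_k^{cc}$ by counting, up to $k=2^{(1-\epsilon)n}$. Their
functions have efficient randomized protocols and therefore lie in $\MA_k^{cc}$.

Our first result determines the largest possible gap, for any number of players.

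\begin{theorem}[Main Result]\label{thm:main}
\mainthm
\end{theorem}

Neither bound can be improved by more than a constant factor. Indeed,
$\ma(F)\leq n+1$ always, and trying all guesses shows that $\ma(F)\leq c2^c$ for
$c=N(-F)$. To our knowledge, the linear lower bound is new even for $k=2$, and
the consequence $\NP_k^{cc}\nsubseteq\BPP_k^{cc}$ is new for $k\geq\log n$.

The function in Theorem~\ref{thm:main} is not explicit. Making it so would
overcome two well-known barriers: the one at $\log n$ players, and the absence
of any explicit $\omega(\sqrt n)$ lower bound for two-party Merlin-Arthur
communication (see~\cite{Wat26}). Our second result goes up to these barriers.
Here \emph{explicit} means computable in time polynomial in $n$ and $k$.

\begin{theorem}[Explicit Separations]\label{thm:explicit}
\explicitthm
\end{theorem}

Part~(i) strengthens all three bounds in (\ref{eq:previous}) with the same upper
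bound on $N(-F)$, and it enlarges the range of $k$ in~\cite{GS10}. Part~(ii)
removes the loss $\delta$. Its lower bounds equal the best that we know for any
explicit function, inside or outside $\coNP_k^{cc}$; these come from discrepancy
estimates~\cite{BNS92,BHK01}. The price is a polylogarithmic upper bound with a
large exponent. We do not know whether $O(\log n)$ is attainable in~(ii).

\subsection{Previous Techniques}

The explicit separations above come from the pattern matrix method~\cite{She11}.
One starts from a dual polynomial for a DNF formula, composes it with a gadget,
and bounds the discrepancy of the result. The criterion of~\cite{GS10}, which
incorporates Klauck's error reduction~\cite{Kla03}, then gives a Merlin-Arthur
lower bound. This route has three sources of loss. Error reduction costs a
square root. The gadget behind (\ref{eq:previous}) costs a factor of $4^kk^2$.
Finally, the formulas have approximate degree $n^{1-\delta}$ rather than
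$\Omega(n)$. They are obtained by repeated hardness amplification, a scheme
introduced by Bun and Thaler~\cite{BT17} and made to work with constant width by
Sherstov~\cite{She22}.

\subsection{Our Approach}

For Theorem~\ref{thm:main}, we assign random sets to the inputs and ask whether
they are disjoint. The sets live in a universe large enough to absorb the square
root. The difficulty is to show that hardness survives when only $2^{n/2}$ sets
are kept on one side. We prove that a protocol for the sample would generalize
to almost all sets, by an argument in the style of the partition testers of
Goldreich, Goldwasser, and Ron~\cite{GGR98}. To pass to $k$ players, we make the
first argument short, so that players $2,\dots,k$ have few possible behaviors.
This asymmetry is borrowed from~\cite{BDPW10}.

For Theorem~\ref{thm:explicit}, we keep the outline of~\cite{BT17,She22}: each
round hides the variables behind a dual polynomial for OR and then stores the
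resulting sparse string compactly. We also keep Sherstov's idea of letting a
round multiply the width by only a constant. What is new is a round whose losses
depend only on the current ratio of input length to degree, and not on the input
length itself. It stores the sparse string in a Bloom filter~\cite{Blo70} laid
out along an expander, and it takes the ratio from $p^{23}$ to $p^{18}$. After
$O(\log\log n)$ rounds the ratio is constant and the width is polylogarithmic.

The last ingredient is a gadget that loses only a factor of $2^k$. As
in~\cite{DPV09}, the first argument is combined with a function of the others.
For that function we use a product in a finite field. Related compositions
appear in lifting theorems for one-way protocols~\cite{YZ25,Wan26}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the model, and Section~\ref{sec:tools} collects
known tools. Section~\ref{sec:dnf} constructs the formulas and the gadget.
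Section~\ref{sec:main} proves the two theorems; the proof of
Theorem~\ref{thm:main} uses nothing from Sections~\ref{sec:tools}
and~\ref{sec:dnf}. Section~\ref{sec:degree} records a consequence for
approximate degree.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. Communication problems take
values in $\moo$, with $-1$ meaning ``true,'' whereas DNF formulas take values
in $\zoo$. The degree of a real function on a hypercube is the degree of its
multilinear representation. We use Hoeffding's inequality: an average of $t$
independent $[0,1]$-valued variables exceeds its mean by $\epsilon$ with
probability at most $\e^{-2\epsilon^2t}$, and likewise from below.

The Margulis-Gabber-Galil graph on any square number of vertices has degree $8$
and nontrivial eigenvalues at most $5\sqrt2$ in absolute
value~\cite[Theorem~8.2]{HLW06}. Since $(5\sqrt2/8)^6<1/2$, its $204\ell$-th
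power gives the following.

\begin{fact}\label{fact:expander}
Let $p=2^\ell$ and let $\nu$ be a power of $4$. There is an explicit
$p^{612}$-regular bipartite multigraph on $[\nu]\times[\nu]$ whose normalized
adjacency matrix $A$ differs from the matrix with all entries $1/\nu$ by at most
$p^{-34}$ in spectral norm. In particular, $A_{ij}\leq1/\nu+p^{-34}$.
\end{fact}

\subsection{Communication Complexity}

A deterministic protocol is a binary tree. Each internal node names a player,
together with the bit that this player sends as a function of the arguments he
sees. Each leaf names an output. The cost is the depth of the tree. A randomized
protocol is a distribution over deterministic ones. We let $R_\epsilon(F)$ be
the least cost of computing $F$ with error $\epsilon$, and $R(F)=R_{1/3}(F)$.

A Merlin-Arthur protocol has a randomized protocol of cost $c_2$ for each proof
$\pi\in\zoo^{c_1}$, and its cost is $c_1+c_2$. On a true input, some proof must
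be accepted with probability at least $2/3$. On a false input, every proof must
be accepted with probability at most $1/3$. Nondeterministic protocols are the
special case without randomness. None of these complexities increases when the
arguments are restricted to subsets.

A \emph{cylinder intersection} is a product $\chi=\phi_1\cdots\phi_k$ of
$\zoo$-valued functions, where $\phi_i$ does not depend on the $i$th argument.
For a sign function $H$ and a distribution $P$, the \emph{discrepancy} is
$\disc_P(H)=\max_\chi|\sum_xP(x)H(x)\chi(x)|$.

\section{Generalized Discrepancy and Dual Polynomials}\label{sec:tools}

\subsection{Generalized Discrepancy}

We quote the generalized discrepancy method and the criterion of Gavinsky and
Sherstov (Theorems~3.4 and~4.1 in the arXiv version of~\cite{GS10}).

\begin{theorem}\label{thm:criterion}
Let $F,H:X_1\times\cdots\times X_k\to\moo$, and let $P$ be a distribution on the
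domain. Put $\alpha=P(F=H=-1)$, $\beta=P(F=-1,H=+1)$, and
$Q=\log\frac{\alpha}{\beta+\disc_P(H)}$. Then
\[ N(F)\geq Q,\qquad
\ma(F)\geq\min\left\{\Omega(\sqrt Q),\,
\Omega\left(\frac Q{\log(2/\alpha)}\right)\right\},\qquad
R_\epsilon(F)\geq\log\frac{\Exp_P[FH]-2\epsilon}{\disc_P(H)}. \]
\end{theorem}

We also need the standard estimate for field multiplication
(cf.~\cite{BHK01}).

\begin{fact}\label{fact:field}
Let $r\geq1$, let $\Lambda:\F_{2^n}\to\F_2$ be linear and nonzero, and let
$\chi$ be a cylinder intersection on $(\F_{2^n})^r$. Then
$|\Exp_y(-1)^{\Lambda(y_1\cdots y_r)}\chi(y)|\leq2^{1-n/2^{r-1}}$.
\end{fact}

\begin{proof}
If $r=1$, then $\chi$ is constant and the left side is $0$. Otherwise, by the
inequality of~\cite{BNS92} (see~\cite[Theorem~3.1]{GS10}), its $2^{r-1}$-th
power is at most
\[ \Exp_{y_i^0,y_i^1\,(i<r)}\left|\Exp_{y_r}
(-1)^{\Lambda\left(y_r\prod_{i<r}(y_i^0+y_i^1)\right)}\right|
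=\Prob\left[\prod_{i<r}(y_i^0+y_i^1)=0\right]\leq(r-1)2^{-n}.\qedhere \]
\end{proof}

\subsection{A Dual Polynomial for OR}

The next lemma is a variant of \v Spalek's construction~\cite{Spa08}; decay
estimates of this kind appear in~\cite{BKT20}. We give a proof because we need
the last two properties in this exact form.

\begin{lemma}\label{lem:or}
For integers $L\geq2$ and $D\geq1$, there are distributions
$\lambda_0,\lambda_1$ on $\{0,1,\dots,LD^2\}$ such that:
\begin{itemize}
\item[\rm(a)] $\lambda_1(0)=0$ and $\lambda_0(0)\geq1-7/L$;
\item[\rm(b)] $\lambda_0$ and $\lambda_1$ have the same moments up to order $D$;
\item[\rm(c)] both have mean at most $7\sqrt D$;
\item[\rm(d)] $|\Exp_{t\sim\lambda_0}(1-\sigma)^t-\Exp_{t\sim\lambda_1}(1-\sigma)^t|\leq2^{-D}$
for $0\leq\sigma\leq1/(4LD)$.
\end{itemize}
\end{lemma}

\begin{proof}
On the set $I=\{0,1\}\cup\{Lj^2:j\in[D]\}$, define
\[ \psi(t)=\prod_{u\in I\setminus\{0\}}(-u)\Big/\prod_{u\in I\setminus\{t\}}(t-u). \]
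By the mean value theorem for divided differences, for every smooth $g$ there is
$\xi\geq0$ with
\begin{equation}\label{eq:divided}
\left|\sum_{t\in I}\psi(t)g(t)\right|
=\frac{L^D(D!)^2}{(D+1)!}\,|g^{(D+1)}(\xi)|\leq(LD)^D|g^{(D+1)}(\xi)|.
\end{equation}
In particular $\sum\psi(t)=0$. Also $\psi(0)=1$ and $\psi(1)<0$. Let
$\lambda_0$ and $\lambda_1$ be the positive and negative parts of $\psi$,
divided by their common mass, which is at least $1$. Then (\ref{eq:divided})
gives~(b). It also gives~(d), since the derivative of order $D+1$ of
$(1-\sigma)^t$ is at most $(2\sigma)^D$ in absolute value for $t\geq0$.

Using $\prod_{i\in[D]\setminus\{j\}}|j^2-i^2|=(D-j)!\,(D+j)!/(2j^2)$, we get
\[ |\psi(Lj^2)|=\frac2{Lj^2-1}\cdot\frac{(D!)^2}{(D-j)!\,(D+j)!}
\leq\frac4{Lj^2}\,\e^{-j^2/(2D)}. \]
Summing over $j$ gives~(a). The same estimate bounds both means by
$1+4\sqrt{\pi D/2}\leq7\sqrt D$.
\end{proof}

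\section{A New Construction of Hard DNF Formulas}\label{sec:dnf}

Throughout this section, $K=10^5$. We have not tried to optimize constants.

\subsection{One Round of Amplification}

We encode a string $z$ by a random matrix with $K$ rows. A \emph{pattern} is a
set of $K$ positions, one in each row. The ones of $z$ will be certified by
patterns, and yet low-degree functions of the matrix will see only much
lower-degree information about $z$.

\begin{lemma}\label{lem:round}
Let $p=2^\ell$ exceed a suitable absolute constant, and let $\nu\geq p^{34}$ be
a power of $4$. There is a randomized map
$\cE:\zoo^\nu\to\zoo^{K\times\nu p^{10}}$, and an explicit family of $p^{622}$
patterns for each $i\in[\nu]$, such that for all $z$ and $i$:
\begin{itemize}
\item[\rm(a)] if $z_i=1$, then with probability $1$ the matrix $\cE(z)$ is all
ones on some pattern of $i$;
\item[\rm(b)] if $z_i=0$, then with probability at least $1-10/p$ it has at
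least $K/2$ zeros on every pattern of $i$;
\item[\rm(c)] if $\Phi$ has degree at most $K\nu/p^8$, then
$z\mapsto\Exp\Phi(\cE(z))$ has degree at most $\nu/p^{23}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\F$ be the field of order $p^{10}$, with distinct elements
$\omega_1,\dots,\omega_K$. Index the columns by $[\nu]\times\F$, and call the
positions in the columns $\{j\}\times\F$ \emph{bucket}~$j$. Take the graph of
Fact~\ref{fact:expander}. At each right vertex $j$, assign to the $p^{612}$
incident edges $e$ distinct polynomials $g_e$ over $\F$ of degree at most $62$
with zero constant term. The patterns of $i$ are
\[ \{(c,(j,\,g_e(\omega_c)+a)):c\in[K]\},\qquad
e=(i,j)\text{ an edge},\quad a\in\F. \]
As in the superimposed codes of~\cite{KS64}, two different patterns share at
most $62$ positions. A uniformly random pattern of $i$ contains a given position
of bucket $j$ with probability $A_{ij}p^{-10}$.

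Take $\lambda_0,\lambda_1$ from Lemma~\ref{lem:or} with $L=p$ and $D=p^{16}$.
They are supported on $[0,p^{33}]$ and have mean at most $7p^8$. Define a
preliminary map $\cE_0$ as follows. Independently for each $i$, draw
$t_i\sim\lambda_{z_i}$ and then draw $t_i$ independent uniform patterns of $i$.
The matrix $\cE_0(z)$ has ones exactly on the union of all the patterns drawn.
Since $\lambda_1(0)=0$, it satisfies~(a).

\medskip\noindent\emph{Step 1: false certificates are rare.}
Let $z_i=0$. Then $t_i=0$ except with probability $7/p$. Fix a pattern of $i$,
lying in bucket $j$, and let $X$ count the draws by indices $i'\ne i$ that meet
it. A draw by $i'$ does so with probability $q_{i'}\leq KA_{i'j}p^{-10}$. Thus
$\sum q_{i'}\leq Kp^{-10}$, and $pq_{i'}t_{i'}\leq1$ always, because
$A_{i'j}\leq2p^{-34}$. Hence
\[ \Exp p^X\leq\prod_{i'}\Exp\e^{pq_{i'}t_{i'}}
\leq\prod_{i'}\left(1+2pq_{i'}\cdot7p^8\right)\leq\e^{14K/p}\leq2. \]
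If $t_i=0$ and the pattern has more than $K/2$ ones, then $X>K/124>624$. This
has probability at most $2p^{-624}$. By a union bound over the patterns of $i$,
the map $\cE_0$ violates~(b) with probability at most $7/p+2/p^2\leq8/p$.

\medskip\noindent\emph{Step 2: approximate degree reduction.}
Put $\Delta=K\nu/p^8$ and $d=\nu/p^{23}$. Let $\cS$ be the family of sets of at
most $\Delta$ positions, so that $|\cS|\leq(\e p^{18})^\Delta$. For $S\in\cS$,
let $u_S(z)$ be the probability that $\cE_0(z)$ vanishes on $S$. We claim that
there is $v_S$ of degree at most $d$, with $v_\varnothing=1$, such that
\begin{equation}\label{eq:relative}
|u_S(z)-v_S(z)|\leq2^{-Dd/4}u_S(z)\qquad\text{for all }z.
\end{equation}
Let $\sigma_i$ be the probability that a random pattern of $i$ meets $S$. Then
\[ u_S(z)=\prod_i\varphi_i(z_i),\qquad
\varphi_i(z_i)=\Exp_{t\sim\lambda_{z_i}}(1-\sigma_i)^t. \]
Call $i$ \emph{heavy} if $\sigma_i>\sigma=1/(4p^{17})$, and \emph{light}
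otherwise. Let $h_j\in[0,K]$ be $p^{-10}$ times the number of positions of $S$
in bucket $j$. Then $\sigma_i\leq(Ah)_i$, and the average of $h$ is at most
$Kp^{-18}\leq\sigma/2$. By Fact~\ref{fact:expander}, the number of heavy indices
is at most
\[ \frac{p^{-68}\|h\|_2^2}{(\sigma/2)^2}\leq64K^2p^{-34}\nu\leq\frac d2. \]

For light $i$, we have $\varphi_i(0)\geq\lambda_0(0)\geq1/2$. So
Lemma~\ref{lem:or}(d) gives $\varphi_i(z_i)=\varphi_i(0)(1+\gamma_iz_i)$ with
$|\gamma_i|\leq\gamma=2^{1-D}$. Obtain $v_S$ from $u_S$ by replacing the factor
$\prod_{i\text{ light}}(1+\gamma_iz_i)$ with its part of degree at most $d/2$.
Then $v_S$ has degree at most $d$. The replaced factor is at least
$(1-\gamma)^\nu\geq2^{-d}$, and it changes by at most
\[ \sum_{r>d/2}\binom\nu r\gamma^r\leq\sum_{r>d/2}(2\e p^{23}\gamma)^r
\leq\sum_{r>d/2}2^{-2Dr/3}\leq2^{-Dd/3}. \]
This proves (\ref{eq:relative}).

\medskip\noindent\emph{Step 3: exact degree reduction.}
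We remove the error with a signed correction, in the spirit of~\cite{RS10,BT17}.
Because the error in (\ref{eq:relative}) is relative, the correction will
preserve both nonnegativity and~(a).

Fix $z$, and let $\pi_0$ be the distribution of $\cE_0(z)$. Let $\pi_1$ be the
distribution obtained by sampling from $\pi_0$, picking $Z_0\in\cS$ uniformly,
and setting every position outside $Z_0$ to $1$. Write $y^Z$ for the matrix
whose set of zeros is $Z$. Then $\pi_1(y^Z)\geq u_Z(z)/|\cS|$ for $Z\in\cS$.
Under the mixture $(1-1/p)\pi_0+\pi_1/p$, the matrix vanishes on $S\in\cS$ with
probability $c_Su_S(z)$, where
\[ c_S=1-\frac1p+\frac1p\Prob[S\subseteq Z_0]\in[0,1] \]
does not depend on $z$. Define
\[ \kappa(y^Z)=\sum_{S\in\cS,\ S\supseteq Z}(-1)^{|S\setminus Z|}
c_S\,(v_S(z)-u_S(z))\qquad(Z\in\cS), \]
and let $\kappa$ vanish on all other matrices. By M\"obius inversion, $\kappa$
gives total weight $c_S(v_S(z)-u_S(z))$ to the matrices that vanish on $S$.

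Since $u_S\leq u_Z$ for $S\supseteq Z$, inequality (\ref{eq:relative}) yields
\[ |\kappa(y^Z)|\leq|\cS|\,2^{-Dd/4}u_Z(z)\leq|\cS|^2\,2^{-Dd/4}\pi_1(y^Z)
\leq\pi_1(y^Z)/p. \]
The last step holds because $Dd=\nu p^{-7}$, whereas
$\log|\cS|=O(\nu p^{-8}\log p)$. Therefore
$\pi=(1-1/p)\pi_0+\pi_1/p+\kappa$ satisfies $0\leq\pi\leq\pi_0+2\pi_1/p$. It
gives weight $c_Sv_S(z)$ to the matrices that vanish on $S$. Taking
$S=\varnothing$ shows that $\pi$ is a probability distribution, and we let
$\cE(z)\sim\pi$.

Property~(a) holds on the supports of $\pi_0$ and $\pi_1$, and hence for $\cE$.
Property~(b) fails with probability at most $8/p+2/p$. Finally, the indicators
of vanishing on $S$, for $S\in\cS$, span the functions of degree at most
$\Delta$. This gives~(c).
\end{proof}

\subsection{Iterating the Construction}

We now apply the lemma recursively to each row. The error probability $10/p$
grows in later rounds, as $p$ shrinks. This does no harm, because a false
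certificate needs errors in $K/2$ independently encoded rows. The outcome is
phrased in terms of bounded indistinguishability~\cite{BIVW16}.

\begin{theorem}\label{thm:dnf}
There is an absolute constant $C\geq2$ with the following property. Let $s\geq0$
be an integer and $\theta$ a power of $4$ such that
$\rho=\theta^{(4/5)^s}\geq C$. Put $w=K^{s+1}$. Then there is a monotone DNF
formula $f$ on $\zoo^{w\times\theta}$, each term of which has one variable in
each row, and there are distributions $\mu_0,\mu_1$ such that:
\begin{itemize}
\item[\rm(a)] $f=1$ on the support of $\mu_1$;
\item[\rm(b)] $\Prob_{\mu_0}[f=1]\leq0.3$;
\item[\rm(c)] $\mu_0$ and $\mu_1$ have the same marginal on every set that has
at most $\theta/\rho$ positions in each row.
\end{itemize}
Moreover, $f$ can be evaluated in time polynomial in $w\theta$.
\end{theorem}

\begin{proof}
Let $\ell=\log\theta/(89-50(4/5)^s)$. For $0\leq r\leq s$, put
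$p_r=2^{\lceil(4/5)^r\ell\rceil}$. Define $\nu_s=\theta$ and
$\nu_r=\nu_{r+1}/p_r^{10}$. We have
\[ \frac{\log\rho}{89}\leq(4/5)^s\ell\leq\frac{\log\rho}{39},\qquad
39\ell-10s\leq\log\nu_0\leq39\ell. \]
So for large $C$, every $p_r$ is large and $s=O(\log\ell)$. It follows that
\begin{equation}\label{eq:parameters}
p_0^{34}\leq\nu_0\leq p_0^{39},\qquad p_{r+1}^{23}\geq p_r^{18},\qquad
p_s^{23}\leq\rho.
\end{equation}
Each $\nu_r$ is a power of $4$ with $\nu_r\geq p_r^{34}$.

Call a function of a matrix \emph{local} if it depends on at most $\theta/\rho$
positions in each row. For $r=s,s-1,\dots,0$, we construct a randomized map
$\cG_r:\zoo^{\nu_r}\to\zoo^{K^{s-r}\times\theta}$ and monotone DNF formulas
$f_{r,i}$, $i\in[\nu_r]$, whose terms have one variable per row, such that:
\begin{enumerate}
\item if $z_i=1$, then $f_{r,i}(\cG_r(z))=1$ with probability $1$;
\item if $z_i=0$, then $f_{r,i}(\cG_r(z))=1$ with probability at most $p_r^{-1/2}$;
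\item if $\Phi$ is local, then $\Exp\Phi(\cG_r(z))$ has degree at most
$\nu_r/p_r^{23}$ in $z$.
\end{enumerate}
For $r=s$, take the identity map and the single variables.

For $r<s$, let $y^1,\dots,y^K$ be the rows of $\cE(z)$, where $\cE$ comes from
Lemma~\ref{lem:round} with $p=p_r$ and $\nu=\nu_r$. Let $\cG_r(z)$ be the stack
of the blocks $Y^c=\cG_{r+1}(y^c)$, generated with independent randomness.
Writing a pattern as its list of columns, put
\[ f_{r,i}=\bigvee_{\text{patterns }(j_1,\dots,j_K)\text{ of }i}\ \
\bigwedge_{c=1}^Kf_{r+1,j_c}(Y^c). \]
Expanding gives a DNF formula of the required shape, and property~1 is clear.
The blocks are independent given $\cE(z)$, so the probability in property~2 is
at most
\[ 10/p_r+p_r^{622}\,p_{r+1}^{-K/4}\leq11/p_r\leq p_r^{-1/2}. \]
A local function is a linear combination of products of local functions of the
$K$ blocks. Hence its expectation given $\cE(z)$ has degree at most
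$K\nu_{r+1}/p_{r+1}^{23}\leq K\nu_r/p_r^8$ in $\cE(z)$, by
(\ref{eq:parameters}). Lemma~\ref{lem:round}(c) now gives property~3.

To finish, apply Lemma~\ref{lem:or} with $L=28$ and
$D=\lfloor K\nu_0/p_0^{23}\rfloor$. By (\ref{eq:parameters}), $D\geq1$ and
$LD^2\leq\nu_0$. To sample from $\mu_0$ or $\mu_1$, draw $t$ from $\lambda_0$ or
$\lambda_1$ respectively, draw a uniform $z\in\zoo^{\nu_0}$ of Hamming weight
$t$, and stack $K$ independent copies $Y^1,\dots,Y^K$ of $\cG_0(z)$. Let
\[ f=\bigvee_{i\in[\nu_0]}\bigwedge_{c=1}^Kf_{0,i}(Y^c). \]
Then (a) holds because $\lambda_1(0)=0$. The probability in~(b) is at most
$7/28+\nu_0p_0^{-K/2}\leq0.3$. The expectation of a local function given $z$ has
degree at most $D$ in $z$. Averaged over strings of weight $t$, it becomes a
polynomial in $t$ of degree at most $D$, so~(c) follows from
Lemma~\ref{lem:or}(b).

Finally, $f$ can be evaluated bottom-up. Each level has at most $w\theta$
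subformulas, and each subformula ranges over $\theta^{O(1)}$ patterns.
\end{proof}

\subsection{From Formulas to Multiparty Problems}

\begin{lemma}\label{lem:gadget}
Let $k\geq2$ and $\rho\geq1$. Let $w,\theta,b$ be positive integers with
$b\geq4(w+\log\rho+2)$ and $b\theta\leq n/2^k$. There is an explicit map
$\Gamma:(\zoon)^k\to\zoo^{w\times\theta}$ such that:
\begin{itemize}
\item[\rm(a)] $\Gamma$ maps the uniform distribution to the uniform distribution;
\item[\rm(b)] the players can compute any one column of $\Gamma$ with $b+w$ bits
of communication;
\item[\rm(c)] if $\psi:\zoo^{w\times\theta}\to\mathbb R$ has $\sum|\psi|=1$ and
is orthogonal to every function of fewer than $\theta/\rho$ columns, then every
cylinder intersection $\chi$ obeys
\[ \left|\Exp\left[2^{w\theta}\,\psi(\Gamma)\,\chi\right]\right|
\leq2^{1-b\theta/(4\rho)}, \]
where the expectation is over a uniform input.
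\end{itemize}
\end{lemma}

\begin{proof}
Write the input as $(x,y)$, where $y=(y_2,\dots,y_k)\in(\F_{2^n})^{k-1}$. From
the first $(b+w)\theta\leq n$ bits of $x$, read elements $x_j\in\F_{2^b}$ and
$x_j'\in\F_2^w$ for $j\in[\theta]$. Let $a_j(y)\in\F_{2^b}$ be the $j$th block
of $b$ bits of the product $y_2\cdots y_k$. Let $\tau:\F_{2^b}\to\F_2^w$ keep
the first $w$ bits. The $j$th column of $\Gamma(x,y)$ is
\[ x_j'+\tau(x_j\,a_j(y)). \]
The masks $x'_j$ ensure~(a). For~(b), player~1 announces $a_j(y)$ and player~2
announces the column.

For~(c), expand $2^{w\theta}\psi(z)=\sum_\xi c_\xi(-1)^{\langle\xi,z\rangle}$
over $\xi\in\F_2^{w\times\theta}$. Here $|c_\xi|\leq1$, and $c_\xi=0$ unless
$\xi$ has at least $\theta/\rho$ nonzero columns. Fix $\xi$ with $r\geq1$
nonzero columns. Write $\chi=\phi_1(y)\chi'(x,y)$, where $\chi'$ collects the
factors of players $2,\dots,k$. By Cauchy-Schwarz,
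\[ \left|\Exp(-1)^{\langle\xi,\Gamma\rangle}\chi\right|^2\leq
\Exp_{x,\tilde x}\left|\Exp_y
(-1)^{\sum_j\langle\xi_j,\tau((x_j+\tilde x_j)a_j(y))\rangle}
\chi'(x,y)\chi'(\tilde x,y)\right|. \]
For fixed $x$ and $\tilde x$, the product $\chi'(x,y)\chi'(\tilde x,y)$ is a
cylinder intersection in $y$. The exponent is a linear function of
$y_2\cdots y_k$. It is nonzero unless $x_j=\tilde x_j$ for all $j$ with
$\xi_j\ne0$, an event of probability $2^{-br}$. By Fact~\ref{fact:field}, the
right side is at most $2^{-br}+2^{1-4n/2^k}\leq2^{1-br}$.

For $r\geq\theta/\rho$, the number of $\xi$ with $r$ nonzero columns is at most
$\binom\theta r2^{wr}\leq(\e\rho2^w)^r\leq2^{br/4}$. As $b\geq12$, the quantity
in~(c) is at most
\[ \sqrt2\sum_{r\geq\theta/\rho}2^{-br/4}\leq2^{1-b\theta/(4\rho)}.\qedhere \]
\end{proof}

\section{Main Results}\label{sec:main}

\subsection{The Optimal Separation}

Fix a sufficiently small absolute constant $\delta\in(0,1/30]$ and let $n$ be
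large. Put
\[ c=\lfloor\delta n\rfloor,\qquad q=n^2,\qquad T=200n,\qquad
M=2^{\lfloor n/2\rfloor},\qquad U=[q]^q. \]
Strings $u,v\in U$ \emph{collide} if $u_i=v_i$ for some $i$. We begin with a
crude rectangle bound of the kind introduced in~\cite{BFS86}.

\begin{lemma}\label{lem:rectangle}
Let $\mu$ be the uniform distribution on $U\times U$. In any rectangle
$A\times B$, the colliding pairs have $\mu$-measure at least
$(\mu(A\times B)-\e^{-q/50})/(2q)$.
\end{lemma}

\begin{proof}
Assume $\mu(A\times B)\geq\e^{-q/50}$, and draw $(u,v)$ uniformly from
$A\times B$. By subadditivity of entropy, the relative entropies of the $2q$
coordinates with respect to the uniform distribution on $[q]$ sum to at most
$q/50$ nats. So for some $i$, those of $u_i$ and $v_i$ sum to at most $1/50$. By
Pinsker's inequality, $u_i$ and $v_i$ are within statistical distance $1/7$.
They are independent, and hence
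\[ \Prob[u_i=v_i]\geq\sum_{a\in[q]}\min\{\Prob[u_i=a],\Prob[v_i=a]\}^2
\geq\frac{(6/7)^2}q\geq\frac1{2q}.\qedhere \]
\end{proof}

We will combine behaviors taken from different inputs, so we need a normal form
in which any two behaviors fit together. A \emph{strategy} is a function
\[ \zoo^c\times[T]\times\zoo^{<2c+2}\to\zoo \]
that maps a proof, a coin value, and a partial transcript to a bit. Given a
proof and a coin value, Alice and Bob play strategies $a$ and $b$ by writing
$2c+2$ bits in alternation, Alice first. They accept if the last bit is $1$. The
pair $(a,b)$ \emph{solves} $(u,v)$ if one of the following holds, and
\emph{fails} on it otherwise:
\begin{itemize}
\item $u,v$ do not collide, and some proof is accepted for at least $3/5$ of the
coin values;
\item $u,v$ collide, and every proof is accepted for at most $2/5$ of the coin
values.
\end{itemize}
The next lemma is Klauck's argument~\cite{Kla03} in average-case form.

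\begin{lemma}\label{lem:average}
Let $V\subseteq U$ with $|V|\geq|U|/2$. Assign strategies $a(u)$ to $u\in U$ and
$b(v)$ to $v\in V$. Then $(a(u),b(v))$ fails on more than a $4^{-c}$ fraction of
the pairs $(u,v)\in U\times V$.
\end{lemma}

\begin{proof}
Suppose not, and draw $(u,v)$ uniformly from $U\times V$. The strings do not
collide with probability $(1-1/q)^q\geq1/4$. So with probability at least $1/5$,
they do not collide and are solved. Hence a single proof is accepted for at
least $3/5$ of the coin values on a $2^{-c}/5$ fraction of the pairs.

Fix this proof, play $O(c)$ times with independent coins, and take the majority,
so that the error drops to $4^{-c}$. This is a randomized two-party protocol of
cost $O(c^2)$, which is at most $q/100$ for small $\delta$. It accepts with
probability at least $2^{-c}/10$. The probability that it accepts and $u,v$
collide is at most $2\cdot4^{-c}$.

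Apply Lemma~\ref{lem:rectangle} to the at most $2^{q/100}$ accepting rectangles,
and average over the coins. Passing from $U\times U$ to $U\times V$ at most
doubles the additive term, so
\[ 2\cdot4^{-c}\geq\frac{2^{-c}/10-2\e^{-q/100}}{2q}. \]
This is false for large $n$.
\end{proof}

We now show that a small set of inputs for Alice is already hard.

\begin{lemma}\label{lem:sample}
There are $u^1,\dots,u^M\in U$ such that for all strategies $a^1,\dots,a^M$, the
set
\[ V(a^1,\dots,a^M)=\{v\in U:\ \exists b\ \forall x\in[M],\
(a^x,b)\text{ solves }(u^x,v)\} \]
has fewer than $|U|/2$ elements.
\end{lemma}

\begin{proof}
A \emph{labeled string} is an element of $U$ together with a strategy. Since
$q\log q+T2^{3c+2}\leq2^{4c}$, there are at most $2^\Lambda$ labeled strings,
where $\Lambda=2^{4c}$. Put $\epsilon=2^{-2c-1}$ and $t=\Lambda/\epsilon$.

Every sequence $\sigma=((v^1,b^1),\dots,(v^t,b^t))$ of labeled strings defines
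an assignment of strategies to all of $U$. Namely, $a_\sigma(u)$ is the first
strategy $a$ such that $(a,b^j)$ solves $(u,v^j)$ for every $j$, or a fixed
default if there is none.

Choose $u^1,\dots,u^M$ independently and uniformly. With positive probability,
every $\sigma$ and every labeled string $(v,b)$ satisfy
\begin{equation}\label{eq:generalize}
\Prob_{u\in U}[(a_\sigma(u),b)\text{ fails on }(u,v)]\leq
\Prob_{x\in[M]}[(a_\sigma(u^x),b)\text{ fails on }(u^x,v)]+\epsilon.
\end{equation}
Indeed, by Hoeffding's inequality this is violated with probability at most
$2^{\Lambda(t+1)}\e^{-2\epsilon^2M}$. That is less than $1$, because
$\Lambda(t+1)\leq2^{10c+2}$ and $2\epsilon^2M=2^{\lfloor n/2\rfloor-4c-1}$. Fix
such strings.

Suppose that $V=V(a^1,\dots,a^M)$ has at least $|U|/2$ elements, and choose a
witness $b(v)$ for each $v\in V$. Call a labeled string $(u,a)$ \emph{bad} if
$(a,b(v))$ fails on $(u,v)$ for more than an $\epsilon$ fraction of $v\in V$.
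Form $\sigma$ from $t$ independent uniform elements $v\in V$, labeled by $b(v)$.
Since $2^\Lambda(1-\epsilon)^t<1$, we can fix $\sigma$ so that every bad labeled
string fails against some entry of $\sigma$.

For each $x$, the strategy $a^x$ succeeds on $u^x$ against every entry of
$\sigma$. By definition, $a_\sigma(u^x)$ then does too, so
$(u^x,a_\sigma(u^x))$ is not bad. Averaging (\ref{eq:generalize}) over $v\in V$
with $b=b(v)$, we find that $(a_\sigma(u),b(v))$ fails on at most a
$2\epsilon=4^{-c}$ fraction of $U\times V$. This contradicts
Lemma~\ref{lem:average}.
\end{proof}

\begin{restate}{thm:main}
\mainthm
\end{restate}

\begin{proof}
We may assume that $n$ is large. Write the input as $(x,y)$, with
$y\in Y=(\zoon)^{k-1}$. Only the first $\lfloor n/2\rfloor$ bits of $x$ will
matter, and we regard them as an element of $[M]$. Take $u^1,\dots,u^M$ from
Lemma~\ref{lem:sample}, and choose $v^y\in U$ independently and uniformly for
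each $y\in Y$. Let $F(x,y)=-1$ if and only if $u^x$ and $v^y$ do not collide.

To certify a collision, guess its position and value. Player~1 checks them
against $v^y$, and player~2 checks them against $u^x$. Thus
$N(-F)\leq4\log n+O(1)$.

Suppose that $\ma(F)\leq c$. Restrict the first argument to $M$ values, one for
each element of $[M]$, and pad the proofs to length $c$. As in Newman's
theorem~\cite{New91}, sample $T$ settings of the public coins. For fixed $y$,
there are $2^cM$ acceptance probabilities, one per proof and $x$. With
probability at least $1-2^{c+1}M\e^{-2T/225}\geq0.9$, the sample estimates all
of them to within $1/15$. So we can fix a sample that is accurate in this sense
for at least $0.9|Y|$ values of $y$. This leaves $2^cT$ deterministic protocols
of cost at most $c$.

The \emph{skeleton} of this system consists of the trees, the speakers, the
outputs, and the message functions of players $2,\dots,k$. Each of those players
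misses $n$ bits of $y$, so each of their message functions is described by
$M|Y|2^{-n}$ bits. Also $\log k\leq2^{n(k-2)}=|Y|2^{-n}$. A skeleton therefore
has a description of length
\[ O(4^cTM2^{-n}|Y|)\leq|Y|/10, \]
uniformly in $k$.

For a fixed $y$, Alice and Bob can simulate the system using two bits per step.
Alice supplies the messages of players $2,\dots,k$. Bob supplies those of
player~1, and he writes the output last. Unused turns are filled with zeros.
Alice's strategy $a^{x,y}$ is determined by $x$, $y$, and the skeleton. Bob's
strategy does not depend on $x$, because player~1 does not see $x$. Hence,
whenever the sample is accurate for $y$,
\begin{equation}\label{eq:event}
v^y\in V(a^{1,y},\dots,a^{M,y}).
\end{equation}

Now fix any skeleton before the strings $v^y$ are chosen. The events
(\ref{eq:event}) are independent, and each has probability less than $1/2$ by
Lemma~\ref{lem:sample}. So $0.9|Y|$ of them occur with probability at most
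$\e^{-0.32|Y|}$. Summing over skeletons,
\[ \Prob[\ma(F)\leq c]\leq2^{|Y|/10}\e^{-0.32|Y|}<1.\qedhere \]
\end{proof}

\subsection{The Explicit Separations}

\begin{restate}{thm:explicit}
\explicitthm
\end{restate}

\begin{proof}
We may assume that $m$ exceeds a large constant, depending on $\delta$ in
part~(i); otherwise, take $F$ to be a single input bit.

We first describe a general composition. Let $\Gamma$ and $\psi$ be as in
Lemma~\ref{lem:gadget}. Let $f$ be a monotone DNF formula whose terms have one
variable per row, and assume that $\psi\geq0$ on $f^{-1}(0)$. Define $F=-1$ if
and only if $f(\Gamma)=0$. The players can certify $F=+1$ by guessing a term and
computing the at most $w$ columns that it involves. Thus
\begin{equation}\label{eq:upper}
N(-F)\leq w(\lceil\log\theta\rceil+b+w).
\end{equation}
Let $P=2^{w\theta-nk}|\psi(\Gamma)|$, which is a distribution by
Lemma~\ref{lem:gadget}(a). Let $H=-1$ exactly where $\psi(\Gamma)>0$. Using
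Lemma~\ref{lem:gadget}(c) and $\sum\psi=0$, the quantities in
Theorem~\ref{thm:criterion} satisfy
\begin{equation}\label{eq:quantities}
\alpha=\sum_{z:f(z)=0}\psi(z),\qquad\beta=0,\qquad\Exp_P[FH]=2\alpha,\qquad
\disc_P(H)\leq2^{1-b\theta/(4\rho)}.
\end{equation}

Let $C$ be the constant of Theorem~\ref{thm:dnf}, and let $s\geq0$ be any
integer with $m^{(4/5)^s}\geq C^2$. Put $w=K^{s+1}$ and
$b=4(w+\lceil\log m\rceil+2)$. Since $s=O(\log\log m)$, both are at most
$\log^{O(1)}m$. Let $\theta$ be the largest power of $4$ with $b\theta\leq m$.
Then $b\theta>m/4$ and $\theta\geq\sqrt m$. So $\rho=\theta^{(4/5)^s}$ lies
between $C$ and $m^{(4/5)^s}$, and both Theorem~\ref{thm:dnf} and
Lemma~\ref{lem:gadget} apply.

Take $f,\mu_0,\mu_1$ from Theorem~\ref{thm:dnf} and put
$\psi=(\mu_0-\mu_1)/\|\mu_0-\mu_1\|_1$. This function has the required
orthogonality, it is nonnegative on $f^{-1}(0)$, and $\alpha\geq0.7/2>1/3$.
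Apply Theorem~\ref{thm:criterion} with $\epsilon=1/10$, and recall that
$R_{1/10}(F)=O(R(F))$. By (\ref{eq:upper}) and (\ref{eq:quantities}),
\begin{equation}\label{eq:tradeoff}
N(-F)=O(w^2+w\log m),\qquad N(F),\,R(F)=\Omega(m/\rho),\qquad
\ma(F)=\Omega(\sqrt{m/\rho}),
\end{equation}
provided that $m/\rho$ exceeds an absolute constant. The function $F$ is
explicit because $f$ and $\Gamma$ are.

For part~(ii), take $s$ as large as possible. Then $\rho<C^{5/2}$, and
(\ref{eq:tradeoff}) is the claim.

For part~(i), take a constant $s\geq1$ with $(4/5)^s\leq\delta$. Then $w=O(1)$
and $\rho\leq m^\delta$, so (\ref{eq:tradeoff}) gives everything except
$N(F)=\Omega(m)$. For that bound we use parity as the dual object, as Rao and
Yehudayoff~\cite{RY15} did for the deterministic complexity of disjointness.
Apply the composition with
\[ w=\rho=1,\qquad b=12,\qquad\theta=\lfloor m/12\rfloor,\qquad
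f=\mathrm{OR},\qquad\psi(z)=2^{-\theta}(-1)^{z_1+\cdots+z_\theta}. \]
Then $\alpha=2^{-\theta}$ and $\disc_P(H)\leq2^{1-3\theta}$. The resulting
function $F'$ has $N(F')\geq2\theta-1$ and $N(-F')=O(\log m)$.

Finally, construct $F$ and $F'$ for input length $\lfloor n/2\rfloor$, place
them on disjoint halves of the arguments, and take their conjunction. Each is
true on some input, so each is a restriction of the conjunction, which inherits
all the lower bounds. Its co-nondeterministic complexity is still $O(\log n)$.
\end{proof}

\section{On the Approximate Degree of DNF Formulas}\label{sec:degree}

The \emph{approximate degree} of a Boolean function is the least degree of a
real polynomial that is within $1/3$ of it at every point. The lower bounds
of~\cite{BT17,She22} for DNF formulas in $n$ variables have the form
$n^{1-\delta}$. Theorem~\ref{thm:dnf} shows that polylogarithmic width is enough
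for a linear bound.

\begin{theorem}
There is an explicit function on $\zoon$ that has a DNF formula of width
$\log^{O(1)}n$ and has approximate degree $\Omega(n)$.
\end{theorem}

\begin{proof}
Let $n$ be large, let $s$ be maximal with $n^{(4/5)^s}\geq C^2$, and put
$w=K^{s+1}$. Let $G\in\F_2^{w\times w'}$ generate an explicit linear code of
length $w'=O(w)$ and minimum distance at least $w$; a Justesen code~\cite{Jus72}
with repeated coordinates will do. Let $\theta$ be the largest power of $4$ with
$w'\theta\leq n$. As above, Theorem~\ref{thm:dnf} applies with $\rho=O(1)$.

Define $g(u^1,\dots,u^\theta)=f(Gu^1,\dots,Gu^\theta)$ for $u^j\in\F_2^{w'}$.
Each term of $f$ depends on at most $ww'$ of the new variables, so $g$ has a DNF
formula of that width. Lift $\mu_0$ and $\mu_1$ by choosing, independently for
each column, a uniformly random preimage under $G$. By the distance of the code,
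any set of fewer than $w$ bits of such a preimage is uniformly distributed,
whatever the column is.

A monomial of degree at most $w\theta/\rho$ involves $w$ or more bits from at
most $\theta/\rho$ of the blocks $u^j$. By Theorem~\ref{thm:dnf}(c), it has the
same expectation under the two lifted distributions. But a polynomial within
$1/3$ of $g$ has expectation at least $2/3$ under one of them, and at most
$0.3+1/3<2/3$ under the other. Its degree therefore exceeds
$w\theta/\rho=\Omega(n)$.
\end{proof}

These formulas have quasipolynomial size. Whether a DNF formula of polynomial
size can have linear approximate degree remains open.

\end{document}
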